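# Polynomial small ball bounds for the passage time in planar first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For first-passage percolation on $\mathbb Z^2$ we prove that $\sup_a\mathbb P(T(0,x)\in[a,a+1])\le C|x|^{-c}$ for some $c>0$, uniformly in the direction of $x$. This improves Elboim's bound $C/\sqrt{\log|x|}$. It holds for every weight distribution that gives mass less than $1/2$ to the minimum of its support, with no assumption on moments or on the limit shape. In particular, the passage time fluctuates polynomially in every direction.

## 1. Introduction

Give the edges of $\mathbb Z^2$ independent weights $t_e$ with common law $G$ on $[0,\infty)$. For a path $p$, let $T(p)=\sum_{e\in p}t_e$ and let $|p|$ be its number of edges. Let $T(u,v)$ be the infimum of $T(p)$ over paths from $u$ to $v$. Write $|x|$ for the $\ell^1$ norm and $t_*$ for the minimum of the support of $G$.

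**Theorem 1.** *Suppose that $G(\{t_*\})<1/2$. There are $c,C>0$, depending only on $G$, such that for all $x\in\mathbb Z^2\setminus\{0\}$,*
$$\sup_{a\in\mathbb R}\ \mathbb P\big(T(0,x)\in[a,a+1]\big)\le C|x|^{-c}.$$

Covering longer intervals by unit intervals gives the following.

**Corollary 2.** *Under the same hypothesis, $\sup_a\mathbb P(T(0,x)\in[a,a+s])\le 2Cs|x|^{-c}$ for all $s\ge1$. In particular, there is $c'>0$ such that $\operatorname{Var}T(0,x)\ge c'|x|^{2c}$ for all large $|x|$, whenever the variance is defined.*

### Previous results

The best small ball bound I know of is $C/\sqrt{\log|x|}$. Pemantle and Peres [12] proved an estimate of this kind for exponential weights. Elboim [7] proved it for all absolutely continuous $G$, answering a question of Ahlberg and de la Riva [1]. Theorem 1 covers all these laws, as well as singular laws and many atomic ones.

For a prescribed direction, the best unconditional fluctuation bounds I know of are also logarithmic. Newman and Piza [10] proved $\operatorname{Var}T(0,x)\ge c\log|x|$. Fluctuations of order at least $\sqrt{\log|x|}$ were established in [4], [5] and [3].

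Polynomial lower bounds were known in directions in which the limit shape is curved [10, 4], but no prescribed direction is known to have this property. For rotationally invariant models, see [2]. A recent manuscript of OpenAI [11] gives a proof of strict convexity of the limit shape for exponential weights. That statement is qualitative and does not supply a power of $|x|$.

Our exponent $c$ is not explicit; the conjectured value is $1/3$. Some restriction on the atom at $t_*$ is necessary. If its mass exceeds the oriented percolation threshold, then $T(0,(k,k))=2kt_*$ with probability bounded below. We do not treat masses between $1/2$ and that threshold.

### Outline

Suppose that $T(0,x)$ lies in a unit interval with probability $|x|^{-o(1)}$. We compare passage times with a linear function $\ell$ that no long path can beat by much. Conditionally on the small ball event, the geodesic has two properties.

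- It wanders by $|x|^{1-o(1)}$. So at most scales it has nearly straight pieces in two different directions.
- The half-plane in front of a typical point of the geodesic has relative entropy $o(\log|x|)$ with respect to an unconditioned environment.

An entropy count finds a scale at which two such pieces, one in each direction, together exceed $\ell$ by at most $1$. By the second property, possible starting points of such pieces are abundant in an unconditioned environment. We can therefore join pieces exactly, end to start, with a few very cheap edges between them. Oriented percolation then produces a long path that beats $\ell$ at a linear rate, which is impossible.

Lemma 5 is a version of the martingale bound of Newman and Piza [10]. The use of entropy across scales is in the spirit of Hochman and Shmerkin [8]. Lemma 11 combines Frostman measures with the usual truncated second moment method. Amplifying cheap crossings of narrow tubes by oriented percolation, and exploiting two competing directions, are ideas that also appear in [11]. No result of [11] is used.

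## 2. Preliminaries

Suppose that Theorem 1 fails. Then there is a sequence of pairs $(x,a)$ with $n:=|x|\to\infty$ such that
$$A:=\{T(0,x)\in[a,a+1]\}\qquad\text{satisfies}\qquad \mathbb P(A)\ge n^{-o(1)}.$$
We work along this sequence, with $n$ large. All $o(\cdot)$ terms are deterministic. Fix
$$K=10^{100},\qquad \eta=K^{-g},\qquad \delta=40K\eta .$$
The integer $g\ge2$ will be chosen in Section 5, depending only on $G$. The constants $c,C,B$ never depend on $g$ or $n$, but the $o(\cdot)$ terms may depend on $g$.

We use two classical estimates.

**Kesten's estimate** [9, Proposition 5.8]. The weights $t'_e=\min(t_e-t_*,1)$ vanish with probability less than $p_c=1/2$. Hence there is $\kappa\in(0,1)$ such that for all $l$,
$$\mathbb P\Big(\text{some self-avoiding path $p$ from $0$ has } |p|\ge l\text{ and }\sum_{e\in p}t'_e<3\kappa l\Big)\le Ce^{-cl}.\tag{1}$$
In particular geodesics exist. Let $\gamma$ be a measurably chosen self-avoiding geodesic from $0$ to $x$.

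**Talagrand's inequality** [13, Theorem 6.6]. A concave $\Lambda$-Lipschitz function of finitely many independent $[0,M]$-valued variables differs from its median by at least $s$ with probability at most $4\exp(-s^2/(16M^2\Lambda^2))$.

### 2.1. Comparison with a linear function

Put $L=\lceil\log^2n\rceil$, $M=L^3$ and $d_0=M^{40}$. Let $\hat T$ denote passage times for the truncated weights $\min(t_e,M)$. Given a linear function $\ell$, the *excess* of a path $p$ from $u$ to $v$ is
$$W(p)=\hat T(p)-\ell(v-u).$$
It is additive under concatenation.

**Lemma 3.** *After decreasing $\kappa=\kappa(G)$, there is a linear function $\ell$ with $\ell(x)\ge(t_*+3\kappa)n$ and $|\ell(e_1)|,|\ell(e_2)|\le M$ such that the following hold on an event $\Omega$ of probability $1-O(1/n)$.*

*(a) Every self-avoiding path $p$ starting within distance $n^2$ of $0$, with $|p|\ge L$, has $\hat T(p)\ge(t_*+3\kappa)|p|$.*

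*(b) If $d_0\le d\le\sqrt n$, $|u|\le n^2$ and $|v-u|\le d$, then every path from $u$ to $v$ has excess at least $-d^{0.6}$.*

*(c) $W(\gamma)\le n^{0.7}$.*

*Proof.* Part (a) follows from (1) and a union bound.

The function $\phi(v)=\mathbb E\hat T(0,v)$ is subadditive and at most $M|v|$. After decreasing $\kappa$, we have $\phi(v)\ge(t_*+3\kappa)|v|$ for all $v$. For large $|v|$ this follows from (1). For the remaining $v\ne0$, use that the four weights $t'_e$ at the origin are all positive with positive probability.

Minimize $\sum_v\lambda_v\phi(v)$ subject to $\lambda_v\ge0$ and $\sum_v\lambda_vv=x$, where $v$ ranges over lattice points with $0<|v|\le\sqrt n$. Linear programming duality gives a linear $\ell$ such that $\ell(x)$ equals this minimum and $\ell(v)\le\phi(v)$ for $|v|\le\sqrt n$. The stated bounds on $\ell$ follow. Some minimizer has at most two nonzero coefficients. Rounding them down and using subadditivity gives
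$$\phi(x)\le\ell(x)+2M\sqrt n.\tag{2}$$

Let $d\ge\max(d_0,|v-u|)$ and $l=\lceil Md/\kappa\rceil$. By (1), outside an event of probability $Ce^{-cl}$, the time $\hat T(u,v)$ equals the minimum over self-avoiding paths with at most $l$ edges. This minimum is concave and $\sqrt l$-Lipschitz in the truncated weights, and both quantities lie in $[0,Md]$. Talagrand's inequality therefore gives
$$\mathbb P\big(|\hat T(u,v)-\phi(v-u)|>d^{0.6}\big)\le C\exp(-cd^{0.2}/M^3)\le Ce^{-cM^5}.\tag{3}$$
A union bound proves (b).

For (c), fix $M_0$ with $\mathbb P(t_e>M_0)<1/10$. Path counting and planar duality show that the following holds with probability $1-O(1/n)$. For every $|z|\le n^2$, each of the annuli $L\le\|y-z\|_\infty\le3L$ and $5L\le\|y-z\|_\infty\le7L$ contains a circuit around $z$ whose weights are at most $M_0$. Each such circuit has total weight less than $M$.

By (a), a $\hat T$-geodesic from $0$ to $x$ stays within distance $n^2$ of $0$. It has no edge with $t_e\ge M$ at a vertex whose sup-distance from both $0$ and $x$ exceeds $3L$, since the inner circuit would give a cheaper bypass. So the outer circuits around $0$ and $x$ are joined by a path with $T\le\hat T(0,x)$.

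Consequently, the part of $\gamma$ from its first visit to the first circuit to its last visit to the second has $T\le \hat T(0,x)+2M$. The rest of $\gamma$ has $O(L^2)$ edges. Thus $\hat T(\gamma)\le\hat T(0,x)+O(ML^2)$, and (c) follows from (2) and (3). ∎

Applying a lattice symmetry, we may assume that $\ell(e_1)\ge|\ell(e_2)|$. Then $\ell(e_1)\ge t_*+3\kappa$.

Call an edge *light* if $t_e\le t_*+\kappa$, and *heavy* if $t_e>t_*+2\kappa$. Edges are light with positive probability. A light edge traversed in direction $e_1$ has excess at most $-2\kappa$. On $\Omega$ we have $|\gamma|\le CMn$, and any $L$ consecutive edges of $\gamma$ include a heavy one.

### 2.2. Levels and blocks

Define $J$ by $K^J\le\ell(x)/\ell(e_1)<K^{J+1}$, and put $N=K^J$. Then $n^{1-o(1)}\le N\le n$. Use the coordinates
$$h(z)=N\,\frac{\ell(z)}{\ell(x)},\qquad \psi(z)=\frac{x_1z_2-x_2z_1}{n}.$$
Both change by at most $1$ along an edge. Also $h(x)=N$, $\psi(x)=0$ and $|z|\le n^{o(1)}(|h(z)|+|\psi(z)|)$.

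For a *level* $k\in\{0,\dots,N-1\}$, let $\tau_k$ be the first time at which $h\ge k$ along $\gamma$. Let $\tau_N=|\gamma|$. Then $k\le h(\gamma(\tau_k))<k+1$. Define
$$\pi_k=\gamma[\tau_k,\tau_{k+1}],\qquad F(k)=W(\gamma[0,\tau_k]).$$
Let $Z_k$ be the last vertex minimizing $h$ on $\gamma[\tau_k,\tau_N]$. After $Z_k$, the geodesic stays in $\{h\ge h(Z_k)\}$. Its part from $\gamma(\tau_k)$ to $Z_k$ has nonnegative excess.

A *block* is a set of levels $\{iK^j,\dots,(i+1)K^j-1\}$. For $j\geq1$ it has $K$ *children*, which are blocks of size $K^{j-1}$. Let $I_j(k)$ be the block of size $K^j$ containing $k$. The *path of a block* is the concatenation of its paths $\pi_k$. Put $J_0=\lfloor J/100\rfloor$ and $R=K^{J_0}$.

**Lemma 4.** *On $\Omega$ the following hold.*

*(a) For $d_0\le m\le\sqrt n$, we have $\sum_{k:|\pi_k|\ge m}|\pi_k|\le CMn\,m^{-0.4}$.*

*(b) The oscillation of $F$ on $I_{J_0}(k)$ is at most $2R^{0.7}$ for all but a fraction $n^{o(1)}R^{-0.1}$ of the levels $k$.*

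*Proof.* Let $d_0\le d\le\sqrt n$ be an integer. Cutting a subpath $p$ of $\gamma$ into pieces of at most $d$ edges gives $W(p)\ge-(|p|/d+1)d^{0.6}$. Take at most $|\gamma|/d$ edge-disjoint subpaths $p_i$ of $\gamma$ and apply this to the complementary subpaths. With Lemma 3(c), we get
$$\sum_iW(p_i)\le n^{0.7}+3|\gamma|d^{-0.4}\le4|\gamma|d^{-0.4}.\tag{4}$$

If $|\pi_k|\ge m$, then $W(\pi_k)\ge3\kappa|\pi_k|-2KM\ge\kappa|\pi_k|$. So (4) with $d=\lfloor m\rfloor$ gives (a).

For (b), take $d=R$. At most $|\gamma|R^{-1.1}$ blocks of size $R$ have a path longer than $R^{1.1}$. In the other blocks, all subpaths have excess at least $-2R^{0.7}$. By (4), at most $4|\gamma|R^{-1.1}$ blocks contain a subpath of excess greater than $R^{0.7}$. There are $N/R$ blocks in total. ∎

### 2.3. Influences

Let $h(e)$ be the smaller value of $h$ at the endpoints of $e$. Set
$$\mathcal A_e=\sigma(t_f:h(f)>h(e)),\qquad p_e=\mathbb P(A,\ e\in\gamma,\ e\text{ heavy}\mid\mathcal A_e).$$

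**Lemma 5.** $\sum_e\mathbb E[p_e^2]\le C$.

*Proof.* Let $\Phi$ be $T(0,x)$ clipped to $[a-1,a+1]$, and let $D_e=\mathbb E[\Phi\mid\mathcal A_e,t_e]-\mathbb E[\Phi\mid\mathcal A_e]$. If $e\ne f$ and $h(e)\le h(f)$, then $D_f$ does not depend on $t_e$, while $D_e$ has mean zero in $t_e$. So the $D_e$ are orthogonal. Since $\mathbb E[\Phi D_e]=\mathbb E D_e^2$, Bessel's inequality gives $\sum_e\mathbb ED_e^2\le\operatorname{Var}\Phi\le1$.

Let $\Phi'$ be obtained by replacing $t_e$ with an independent weight conditioned to be light. If $e$ is heavy then $\Phi\ge\Phi'$. If also $A$ occurs and $e\in\gamma$, then $\Phi-\Phi'\ge\kappa$. Hence
$$\kappa p_e\le\mathbb E\big[(\Phi-\Phi')\mathbf 1_{e\text{ heavy}}\mid\mathcal A_e\big]\le\Big(1+\frac1{\mathbb P(e\text{ light})}\Big)\mathbb E\big[|D_e|\mid\mathcal A_e\big].$$
Square, take expectations and sum over $e$. ∎

On $\Omega$, the geodesic has at least $\lfloor n/L\rfloor$ heavy edges. For $w\ge1$, at most $CMnw$ edges within distance $CMn$ of $0$ lie in $\{|\psi|\le w\}$. Lemma 5 and Cauchy–Schwarz give
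$$\mathbb P\big(A\cap\Omega\cap\{\max\nolimits_\gamma|\psi|\le w\}\big)\le CL\sqrt{Mw/n}.$$
We can therefore fix $w=n^{1-o(1)}$ such that
$$A':=A\cap\Omega\cap\{\max\nolimits_\gamma|\psi|>w\}\qquad\text{satisfies}\qquad\mathbb P(A')\ge n^{-o(1)}.$$

### 2.4. An entropy lemma

**Lemma 6.** *Let $\nu$ and $P$ be probability measures with relative entropy $\mathrm{KL}(\nu\|P)=o(J)$. Let $f_0,\dots,f_J$ be the densities of $\nu$ with respect to $P$ along a filtration. Then for all but $o(J)$ indices $j$, with $\nu$-probability $1-o(1)$,*
$$K^{-|j-i|/4}\le f_j/f_i\le K^{|j-i|/4}\qquad\text{for all }i.$$

*Proof.* The numbers $\iota_j=\mathbb E_\nu\log(f_j/f_{j-1})$ are nonnegative and sum to $o(J)$. By Pinsker's inequality,
$$\mathbb E_\nu\big(\log(f_j/f_{j-1})\big)_-\le\mathbb E_P(f_{j-1}-f_j)_+\le\sqrt{\iota_j/2}.$$
So $\mathbb E_\nu|\log(f_j/f_{j-1})|\le\iota_j+\sqrt{2\iota_j}$, and these quantities also sum to $o(J)$. By the Hardy–Littlewood maximal inequality on $\mathbb Z$, the number of $j$ for which the claimed bounds fail is at most $C\sum_j|\log(f_j/f_{j-1})|$. Take expectations and apply Markov's inequality. ∎

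## 3. Two ways of sampling a point of the geodesic

We describe the construction for the sign $+$. For the sign $-$, replace $\psi$ by $-\psi$.

The *rise* of a block $I$ is the maximum of $\psi(\gamma(t))-\psi(\gamma(s))$ over times $s\le t$ in its path. Rise is subadditive under concatenation. Put $\theta(I)=\operatorname{rise}(I)/|I|$.

A block of size at least $K^g$ splits into $1/\eta$ blocks of size $\eta|I|$, which we call its *cells*. Call $I$ *straight* if each of its cells $I'$ satisfies $\theta(I')\le(1+\eta)\theta(I)$.

Given an integer $m$, call a level $k$ *regular* if $k\ge2m$, the oscillation bound of Lemma 4(b) holds, and
$$|\pi_{k'}|\le\max(m,\eta|k'-k|)\qquad\text{for all }k'.\tag{5}$$
Write $\omega$ for the weight configuration and $U$ for the uniform law on levels.

**Proposition 7.** *There are an integer $m$ with $d_0\le m\le n^{o(1)}$, a probability measure $Q$ on pairs $(\omega,k)$, deterministic numbers $\theta_j>0$ with $\max_j|\log\theta_j|=o(\log n)$, and a set $\mathcal J\subset\{g,\dots,J\}$ of size $J-o(J)$, with these properties.*

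*(a) $Q\le n^{o(1)}\,\mathbb P\otimes U$. Also, $Q$-almost surely, $\omega\in A'$ and $k$ is regular.*

*(b) $Q$-almost surely, for all $j\in\mathcal J$, the block $I_j(k)$ is straight and $|\log\theta(I_j(k))-\log\theta_j|\le\eta$.*

*Proof.* Fix $\omega\in A'$. All estimates below are uniform in $\omega$. Since $\psi$ vanishes at both ends of $\gamma$, the full block $I_J$ has rise at least $w$. Thus $|\log\theta(I_J)|=o(\log n)$.

Choose nested blocks $I_J\supset\dots\supset I_0=\{k\}$ by repeatedly picking a child with probability proportional to its rise. By subadditivity, a given level $k$ has probability at most $|\pi_k|/w$. By Lemma 4(a), there is $m_1=n^{o(1)}$ such that $|\pi_k|<m_1$ with probability $1-o(1)$. Since $\theta(I_0)\le|\pi_k|\le CMn$,
$$\mathbb E\big[\log\theta(I_0)-\log\theta(I_J)\big]\le o(J).\tag{6}$$

For a block $I$, let $(q_i)$ be the probabilities of its children. Let $y\ge1$ be the sum of their rises divided by $\operatorname{rise}(I)$. Passing to child $i$ multiplies $\theta$ by $yKq_i$. So the mean increment of $\log\theta$ is
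$$\Delta(I)=\log y+\sum_iq_i\log(Kq_i),$$
a sum of two nonnegative terms. By (6), $\sum_j\mathbb E\Delta(I_j)=o(J)$. As in Lemma 6, the mean absolute increment is at most $\Delta(I)+\sqrt{2\Delta(I)}$. Hence $j\mapsto\log\theta(I_j)$ has expected total variation $o(J)$.

If $\Delta(I)\to0$, then every $q_i\to1/K$, and the ratio of each child's $\theta$ to $\theta(I)$ tends to $1$. Iterating this $g$ times shows that
$$\mathbb E[\Delta(I_j)+\dots+\Delta(I_{j-g+1})\mid I_j]$$
is bounded below, by a positive number depending only on $K$ and $g$, whenever $I_j$ is not straight. So the expected number of non-straight $I_j$ is $o(J)$.

With probability at least $1/2$, therefore, we have $|\pi_k|<m_1$, the total variation is $o(J)$, and only $o(J)$ blocks are not straight. On this event we record two things.

- The set of indices of non-straight blocks.
- An $\eta\mathbb Z$-valued approximation to the sequence $\log\theta(I_j)$. Start with a nearest point of $\eta\mathbb Z$, and round again only when the error exceeds $\eta$. Its total variation is at most three times that of the original sequence.

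There are $e^{o(J)}=n^{o(1)}$ possible records. Sample $\omega$ from $\mathbb P(\cdot\mid A')$, sample $k$ as above, and condition on this event and on the most likely record. The resulting law satisfies (b) and is at most $n^{o(1)}\mathbb P\otimes U$.

Finally, by Lemma 4(a), condition (5) fails for at most
$$\sum_{k':|\pi_{k'}|>m}\big(2|\pi_{k'}|/\eta+1\big)\le CMn\,m^{-0.4}/\eta$$
levels. Together with Lemma 4(b), this lets us choose $m=n^{o(1)}$ so that $k$ is regular with probability $1-o(1)$ under our law. Condition on regularity. ∎

For regular $k$, the point $Z_k$ is close to $\gamma(\tau_k)$. Indeed, if $Z_k\in\pi_{k'}$ with $k'\geq k$, then $|\pi_{k'}|>k'-k-1$. So (5) gives
$$k'\le k+m,\qquad k-m\le h(Z_k)<k+1.\tag{7}$$

**Lemma 8.** *Let $j\in\mathcal J$ and $r=K^j$, with $\eta r\ge m$. Then, $Q$-almost surely, the oscillation of $\psi-\theta_jh$ on the path of $I_j(k)$, with its first and last cells removed, is at most $15\eta\theta_jr$.*

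*Proof.* Write $\theta=\theta(I_j(k))$, and let $k_0$ be the first level of this block. Any $l$ consecutive cells have rise at most $l(1+\eta)\eta\theta r\le(l+1)\eta\theta r$. For $l=1/\eta-1$, the first bound is less than $\theta r$. So times $s\le t$ attaining the rise $\theta r$ lie in the first and last cells respectively.

Let $z$ be a vertex on the path of the $i$th cell, where $1<i<1/\eta$. Apply the rise bound from $\gamma(s)$ to $z$ and from $z$ to $\gamma(t)$. This gives
$$|\psi(z)-\psi(\gamma(s))-i\eta\theta r|\le2\eta\theta r.$$
By (5), $|h(z)-k_0-i\eta r|\le3\eta r$. Thus $\psi-\theta h$ oscillates by at most $10\eta\theta r$, and $h$ by at most $2r$. Now use $|\theta-\theta_j|\le2\eta\theta_j$. ∎

The *environment seen from $z$* is $\omega$ translated by $-z$ and restricted to the edges in $\{h\ge0\}$.

**Lemma 9.** *Let $\nu$ be the law under $Q$ of the environment seen from $Z_k$. Then $\mathrm{KL}(\nu\|\mathbb P)=o(J)$.*

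*Proof.* For $\omega\in A'$ and regular $k$, the path $\gamma[\tau_{k-2m},\tau_{k-m-1}]$ has at least $m-1\ge L$ edges. So it contains a heavy edge $e$. By (5) and (7), $h(e)<h(Z_k)$ and $e$ is within distance $4m^2$ of $Z_k$. Also, a given vertex equals $Z_k$ for at most $m+2$ regular levels.

Let $E$ be an event in the half-plane $\{h\ge0\}$, and let $E_z$ be its translate to $z$. If $h(e)<h(z)$, then $E_z\in\mathcal A_e$. Sum over $|z|\le CMn$ and over edges $e$ within distance $4m^2$ of $z$ with $h(e)<h(z)$. We obtain
$$\nu(E)\le n^{-1+o(1)}\sum_{z,e}\mathbb E[p_e\mathbf 1_{E_z}]\le n^{-1+o(1)}\sqrt{\mathbb P(E)}\sum_{z,e}\|p_e\|_2\le D\sqrt{\mathbb P(E)},$$
where $1\le D\le n^{o(1)}$. The last step uses Lemma 5 and Cauchy–Schwarz: at most $n^{2+o(1)}$ edges occur, each at most $n^{o(1)}$ times.

So $\nu$ has a density $f$. Since $\mathbb P(f>t)\le\nu(f>t)/t$, we get $\nu(f>t)\le D^2/t$. Therefore $\mathbb E_\nu\log f\le2\log D+1$. ∎

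We write $Q^\pm$, $\theta_j^\pm$, $\mathcal J^\pm$ and $\nu^\pm$ for the objects obtained with the two signs.

## 4. Steps with negative total excess

We now extract a statement about the unconditioned law $\mathbb P$. Suppose that we are given numbers $\rho,B\ge1$ and linear coordinates $(X,Y)$ with $h=\rho(X+Y)$.

A *horizontal fan* is a finite set of vertices, with $X$-diameter at most $4$ and $Y$-diameter at most $2\delta$, that supports a probability measure $\xi$ satisfying
$$\xi\{h\in I\}\le B(|I|/\rho)^{1/2}\quad\text{for every real interval $I$ of length }|I|\ge1.\tag{8}$$

A *horizontal step* has a length $b\le K$ and a cost $s$. A path $p$ from $u$ to $v$ is *admissible* for this step if

- $W(p)\le s$ and $|X(v-u)-b|\le2$;
- every vertex $z$ of $p$ satisfies $h(u)\le h(z)\le h(v)$ and $|Y(z-u)|\le\delta$.

The *image* of a set under the step is the set of endpoints of admissible paths starting in it.

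Let $E(u)$ be the set of edges that lie in $u+\{0\le h\le3K\rho,\ |Y|\le\delta\}$ and have an endpoint with $h>h(u)$. Call the step *available* if there is a function $\zeta\ge0$ of the weights in $E(0)$ with the following two properties.

**(S1)** We have $1/B\le\mathbb E\zeta\le1$. On $\{\zeta>0\}$, the image of $\{0\}$ contains a horizontal fan.

**(S2)** For each $d\ge0$ there is $\zeta_d\ge0$, depending only on the edges of $E(0)$ that lie in $\{h\le d\}$, such that
$$\mathbb E\zeta_d\le1,\qquad \zeta\le B\Big(1+\frac\rho{1+d}\Big)^{1/4}\zeta_d.$$

Vertical fans and steps are defined by exchanging $X$ and $Y$.

**Proposition 10.** *There is $B=B(G)$ such that, for large $n$, one can choose $\rho$ and $(X,Y)$ with $\delta\rho\ge1$ and*
$$|z|\le n^{0.01+o(1)}(|X(z)|+|Y(z)|)\tag{9}$$
*so that the following holds. For each $(\alpha,\beta)\in\{(2,1),(1,2)\}$ there is an integer $b\ge1000$, an available horizontal step of length $\alpha b$, and an available vertical step of length $\beta b$, whose costs sum to at most $-1$.*

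*Proof.* **Choosing a scale.** Sample $(\omega^\pm,k^\pm)$ independently from $Q^\pm$. Let $F^\pm$ be the function $F$ in the environment $\omega^\pm$, and put
$$V=\lfloor F^+(k^+)+F^-(k^-)\rfloor.$$
Let $\mathcal G_j$ be generated by $\omega^\pm$ and $I_j(k^\pm)$. Let $\Lambda_j\in\{0,\dots,K-1\}^2$ record which children of these two blocks contain $k^+$ and $k^-$.

Write $H$ for Shannon entropy. Proposition 7(a) gives $H(k^\pm\mid\omega^\pm)\ge\log N-o(J)$. Hence $H(k^+,k^-\mid\mathcal G_{J_0})\ge(2-o(1))\log R$. By regularity, $V$ takes at most $4R^{0.7}+2$ values given $\mathcal G_{J_0}$. The chain rule yields
$$\sum_{j=1}^{J_0}H(\Lambda_j\mid\mathcal G_j,V)=H(k^+,k^-\mid\mathcal G_{J_0},V)\ge(1.3-o(1))J_0\log K.$$
Each term is at most $2\log K$. So at least $J_0/5$ indices $j\le J_0$ satisfy
$$H(\Lambda_j\mid\mathcal G_j,V)\ge1.1\log K.\tag{10}$$

For each sign, we apply Lemma 6 twice, omitting the sign from the notation.

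- Apply it to $\nu$ and $\mathbb P$. Here $f_0=1$, and for $i\geq1$, $f_i$ is the density on the edges in $\{0\le h\le2K^i\}$.
- Apply it to $Q$ and the product of its $\omega$-marginal with $U$. Their relative entropy is at most $\mathrm{KL}(Q\|\mathbb P\otimes U)=o(J)$. The filtration reveals $\omega$ and then successively smaller blocks. Its densities are $NK^{-i}Q_\omega(I_i(k))$, where $Q_\omega$ is the conditional law of $k$.

We can thus fix $j\in\mathcal J^+\cap\mathcal J^-\cap[J_0/10,J_0]$ satisfying (10), such that under each of $Q^\pm$ the following hold with probability $1-o(1)$.

1. $Q_\omega(I_i(k))\le K^{-(j-i)/2}Q_\omega(I_j(k))$ for all $i\le j$.
2. The environment seen from $Z_k$ belongs to $E^*:=\{f_j\le K^{(j-i)/4}f_i\text{ for all }i\le j\}$.

Call $(\omega,k)$ *good* if these two conditions hold and $k$ is in neither the first nor the last cell of $I_j(k)$. By the first condition, the probability of not being good is at most $2K^{-g/2}+o(1)<1/1000$.

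Put $\rho=K^{j-1}$ and
$$X=\frac{\theta_j^-h+\psi}{\rho(\theta_j^++\theta_j^-)},\qquad Y=\frac{\theta_j^+h-\psi}{\rho(\theta_j^++\theta_j^-)}.$$
Then $h=\rho(X+Y)$ and $n^{0.001-o(1)}\le\rho\le n^{0.01}$, so (9) holds. Also $m=o(\rho)$, and $X$ and $Y$ change by $o(1)$ along an edge.

**Finding pieces with small total excess.** Fix $(\alpha,\beta)$ and write $\Lambda_j=\Lambda=(\Lambda^+,\Lambda^-)$. Let $\mathcal H$ be generated by $\mathcal G_j$, $V$, $\beta\Lambda^+-\alpha\Lambda^-$ and $\Lambda^+\bmod2000$. The last two variables jointly take at most $6000K$ values. So (10) gives $H(\Lambda\mid\mathcal H)\ge0.05\log K$.

Take a second copy of $(k^+,k^-)$, conditionally independent given $\mathcal H$, with child positions $\Lambda'$. Fano's inequality gives
$$0.05\log K\le H(\Lambda\mid\Lambda')\le\log2+2\,\mathbb P(\Lambda\ne\Lambda')\log K.$$
Thus $\mathbb P(\Lambda\ne\Lambda')\ge1/50$. When $\Lambda\ne\Lambda'$, their difference is $b(\alpha,\beta)$ for an integer $b$ with $|b|\ge1000$.

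By symmetry and the pigeonhole principle, there are deterministic $\sigma$ and $\sigma'=\sigma+b(\alpha,\beta)$, with $b\ge1000$, such that
$$\mathbb P(\Lambda=\sigma,\ \Lambda'=\sigma',\ \text{all four levels are good})\ge K^{-5}.\tag{11}$$
Define
$$u(v)=\mathbb P(\Lambda=\sigma,\ V=v,\ k^+\text{ and }k^-\text{ are good}\mid\mathcal G_j),$$
and define $u'(v)$ in the same way with $\sigma'$. Given $\mathcal G_j$, the probability in (11) is $\sum_vu(v)u'(v)/u''(v)$. Here $u''(v)\ge\max(u(v),u'(v))$ is the conditional probability of the corresponding atom of $\mathcal H$. Therefore $\mathbb E\sum_v\min(u(v),u'(v))\ge K^{-5}$.

Now take instead a copy $(\tilde k^+,\tilde k^-)$ that is conditionally independent given only $\mathcal G_j$. Consider the event that all four levels are good, the child positions are $\sigma$ and $\sigma'$, and $\tilde V\le V$. It has probability
$$\mathbb E\sum_{v'\le v}u(v)u'(v')\ge\frac12\,\mathbb E\Big(\sum_v\min(u(v),u'(v))\Big)^2\ge q:=\frac12K^{-10}.$$

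For each sign, let $S^\pm=F^\pm(\tilde k^\pm)-F^\pm(k^\pm)$ if both levels are good and lie in the prescribed children. Otherwise let $S^\pm=+\infty$. We have shown that $\mathbb P(S^++S^-\le1)\ge q$.

Let $s^\pm$ be the least number with $\mathbb P(S^\pm\le s^\pm)\ge q/3$. Then
$$s^++s^-\le1.\tag{12}$$
Indeed, otherwise $S^++S^-\le1$ would force $S^+<s^+$ or $S^-<s^-$, an event of probability at most $2q/3$.

**Constructing the steps.** We treat the sign $+$, which gives the horizontal step. The other sign is symmetric.

With $Q$-probability at least $q/6$, the pair $(\omega,k)$ satisfies $\mathbb P(S^+\le s^+\mid\omega,k)\ge q/6$. Fix such a pair; it is necessarily good. For each $\tilde k$ with $S^+\le s^+$, take the part of $\gamma$ from $Z_k$ to $\gamma(\tau_{\tilde k})$ and translate it by $-Z_k$. Call its endpoint $v$. By (7), Lemma 8 and the definition of $Z_k$, this path has the following properties.

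- It lies in the tube $\mathcal T=\{0\le h\le2K\rho,\ |Y|\le\delta/2\}$ and in $\{h\le h(v)\}$.
- Its excess is at most $F(\tilde k)-F(k)\le s^+$.
- Its endpoint satisfies $|X(v)-\alpha b|\le3/2$.

These endpoints contain a horizontal fan. To see this, let $\xi$ be the law of $v$ conditioned on $S^+\le s^+$. An $h$-interval of length $d\le\rho$, with $K^i\le d<K^{i+1}$, involves levels $\tilde k$ from at most $K+3$ blocks of size $K^i$. By the first condition in the definition of goodness, its $\xi$-mass is at most
$$\frac6q(K+3)K^{-(j-i)/2}\le\frac6q(K+3)(d/\rho)^{1/2}.$$
For $d>\rho$, (8) is trivial.

Let $\Gamma$ be the event that the endpoints of paths from $0$ with the three listed properties contain a horizontal fan. It belongs to the $\sigma$-field $\mathcal F_{\mathcal T}$ of the edges in $\mathcal T$. We have shown that $\nu(\Gamma\cap E^*)\ge q/6$. Under $\mathbb P$, set
$$\zeta^0=\mathbb E[f_j\mathbf 1_{\Gamma\cap E^*}\mid\mathcal F_{\mathcal T}].$$
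Then $q/6\le\mathbb E\zeta^0\le1$, the variable $\zeta^0$ vanishes off $\Gamma$, and
$$\zeta^0\le K^{(j-i)/4}\,\mathbb E[f_i\mid\mathcal F_{\mathcal T}]\qquad(0\le i\le j).\tag{13}$$
The last conditional expectation has mean $1$. It is constant for $i=0$. For $i\geq1$, by independence, it depends only on the edges in $\mathcal T\cap\{h\le2K^i\}$.

Finally, put $m_0=\lceil1/\kappa\rceil$. Let $\zeta$ be the translate of $\zeta^0$ to $m_0e_1$, multiplied by the indicator that all edges of the segment $[0,m_0e_1]$ are light. The two factors are independent, and a light segment has excess at most $-1$. Prepending it gives (S1) for the step of length $\alpha b$ and cost $s^+-1$.

For (S2), use (13) with the largest $i\in[1,j]$ such that $m_0+2K^i\le d$, or with $i=0$ if there is none. All constants depend only on $K$, $\kappa$ and the probability of being light. By (12), the two costs sum to at most $-1$. ∎

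## 5. Joining the steps

From now on we work under $\mathbb P$. A random set $S$ of vertices is *adapted* if, for each $v$, the event $\{v\in S\}$ depends only on the edges lying in $\{h\le h(v)\}$. Images of adapted sets are adapted, because $h$ is maximal at the endpoint of an admissible path.

**Lemma 11.** *Fix an available vertical step. Let $S$ be an adapted subset of a deterministic finite set $\bar S$. Then*
$$\mathbb P(S\text{ contains a horizontal fan, but its image contains no vertical fan})\le C\delta^{1/4}.$$
*The bound also holds conditionally on any deterministic collection of edges disjoint from $\bigcup_{v\in\bar S}E(v)$. The same is true with "horizontal" and "vertical" exchanged.*

*Proof.* Assign capacities to the following sets of vertices:

- capacity $1$ to $\mathbb Z^2$;
- capacity $B(2^i/\rho)^{1/2}$ to each dyadic slab $\{l2^i\le h<(l+1)2^i\}$, for $i\ge0$ and $l\in\mathbb Z$;
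- capacity $B(3\delta)^{1/2}$ to each column $\{l\delta\le X<(l+1)\delta\}$, for $l\in\mathbb Z$.

The measure $\xi$ of a horizontal fan respects all these capacities. For columns, note that $h$ varies by at most $3\delta\rho$ on the intersection of the fan with a column.

Process the points of $S$ in increasing order of $h$, breaking ties in a fixed way. Give each point $v$ the largest mass $\mu(v)$ allowed by the remaining capacities. Set $\mu=0$ off $S$. Then $\mu(v)$ depends only on the edges lying in $\{h\le h(v)\}$.

If $S$ contains a horizontal fan, then $\mu(S)\ge1/2$. Indeed, unless $\mu(S)=1$, every point of $S$ lies in a saturated slab or column. The maximal saturated slabs are disjoint, and so are the saturated columns. Their capacities thus sum to at most $2\mu(S)$, and this sum is at least $\xi(S)=1$.

Let $\zeta(v)$ and $\zeta_d(v)$ denote the translates of $\zeta$ and $\zeta_d$ to $v$. Put
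$$\Sigma=\sum_v\mu(v)\big(\zeta(v)-\mathbb E\zeta\big).$$
On the event in the lemma, $\zeta(v)=0$ for all $v\in S$. Hence $\Sigma\le-1/(2B)$ on that event. It suffices to prove that $\mathbb E\Sigma^2\le C\delta^{1/4}$.

Expand the square and consider a pair $v,v'$ with $h(v)\le h(v')$. If $E(v)$ and $E(v')$ are disjoint, then $\zeta(v')$ is independent of $(\mu(v),\mu(v'),\zeta(v))$. The term then has mean zero.

Every remaining $v'$ lies in one of the sets
$$N_d(v)=\{v':|X(v'-v)|\le2\delta,\ d\le h(v'-v)<\max(2d,1)\},$$
where $d\in\{0,1,2,4,\dots\}$ and $d\le3K\rho$. The capacities give the deterministic bound
$$\mu(N_d(v))\le c_d:=C\min\Big\{\Big(\frac{1+d}\rho\Big)^{1/2},\ \delta^{1/2}\Big\}.$$

Write $B_d=B(1+\rho/(1+d))^{1/4}$. For $v'\in N_d(v)$, the variable $\zeta(v')$ is independent of $(\mu(v),\mu(v'),\zeta_d(v))$. Moreover $\zeta_d(v)$ is independent of $\mu(v)$. By (S2),
$$\sum_{v'\in N_d(v)}\mathbb E[\mu(v)\mu(v')\zeta(v)\zeta(v')]\le B_d\,\mathbb E[\mu(v)\zeta_d(v)\mu(N_d(v))]\le B_dc_d\,\mathbb E\mu(v).$$
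The product of the two centered variables is at most $\zeta(v)\zeta(v')+1$, and $\sum_v\mu(v)\le1$. Therefore
$$\mathbb E\Sigma^2\le2\sum_d(B_d+1)c_d\le C\delta^{1/4}.$$
For the last inequality, split the sum at $1+d=\delta\rho$ and bound each part by a geometric series.

The conditional statement has the same proof, since $S$ remains adapted after the other weights are fixed. ∎

### Proof of Theorem 1

Use the four steps of Proposition 10. Call a horizontal step followed by its associated vertical step a *move*. Every move has excess at most $-1$. In the coordinates $(X,Y)$, the two types of move have displacements
$$b_1(2,1)\quad\text{and}\quad b_2(1,2),\qquad 1000\le b_1,b_2\le K,$$
up to an error of at most $3$ in each coordinate. All squares below are sup-norm balls in these coordinates.

**An oriented lattice.** Put $D=10K$. For a site $z=(z_1,z_2)\in\mathbb Z_{\ge0}^2$, let
$$\mathbf c(z)=z_1(30D,20D)+z_2(20D,30D).$$
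Its *box* and its *region* are the squares about $\mathbf c(z)$ of radii $D$ and $50D$. The regions of sites at $\ell^1$ distance greater than $20$ are disjoint. A *patch* is a square of radius $3$ centered at a point of the box with integer $(X,Y)$-coordinates. Every fan in the box lies in a patch.

Fix a patch of $z$ and a successor $z'\in\{z+e_1,z+e_2\}$. The vector from the center of the patch to $\mathbf c(z')$ equals $s(2,1)+t(1,2)$, with $s,t>0$ and $16D\le s+t\le18D$. Prescribe $\lfloor s/b_1\rfloor$ moves of the first type, followed by $\lfloor t/b_2\rfloor$ moves of the second.

This sequence is nonempty. From any point of the patch it ends in the box of $z'$, since the total error is at most $3+3K+54D/1000<D$. All its admissible paths, and all the sets $E(v)$ involved, lie in the region of $z$.

Let $S_0$ be a deterministic vertical fan containing the origin. One exists by (S1) and translation. Define adapted sets $S_z$ recursively, as follows. For each patch of $z$ and each successor $z'$, intersect $S_z$ with the patch and take successive images under the prescribed steps. Let $S_{z'}$ be the union of the final images, over all predecessors and patches.

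Call $z$ *bad* if, at some step of one of these sequences starting from $z$, the failure event of Lemma 11 occurs. The number of steps to be checked depends only on $K$. Hence
$$\mathbb P(z\text{ is bad}\mid\text{edges outside the region of }z)\le\varepsilon:=C\delta^{1/4}.\tag{14}$$
If $S_z$ contains a vertical fan and $z$ is not bad, then $S_{z'}$ contains a vertical fan for both successors $z'$.

**Survival.** Whether $z$ is bad depends only on the regions of sites $y\le z$, in the coordinatewise order. Consider a finite set of sites at pairwise distances greater than $40$, and let $z$ maximize $z_1+z_2$ in this set.

If $z'$ is another member and $y\le z'$, then $|y-z|>20$. Otherwise we would have $|z'-y|=|z'|-|y|\le|z|-|y|\le20$, and so $|z'-z|\le40$. Thus the badness of the other members does not depend on the region of $z$, and we can apply (14) inductively.

Every set of $l$ sites contains such a separated subset of size at least $l/81^2$. So any $l$ given sites are all bad with probability at most $\varepsilon^{l/81^2}$, provided $\varepsilon\le1$.

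We now use the usual contour argument [6]. Consider the endpoints of oriented paths from $0$ on which no site, except possibly the last, is bad. If this set is finite, its outer boundary is a dual circuit of some length $l$ around $0$. Half of the circuit's edges separate a site of the set from a successor outside it, and each such site is bad. The circuit thus determines at least $l/4$ bad sites. The set is therefore finite with probability at most
$$\sum_{l\ge4}l\,3^l\,\varepsilon^{l/(4\cdot81^2)}.$$
The constant in (14) does not depend on $g$. We now fix $g$ so large that this sum is at most $1/2$.

**The contradiction.** With probability at least $1/2$, there is then a site $z$ with $z_1+z_2=\lceil n^{0.3}\rceil$ and $S_z\ne\emptyset$. This gives a path from some $u\in S_0$ to some $v\in S_z$ consisting of at least $n^{0.3}$ moves. Its excess is at most $-n^{0.3}$.

By (9), both $|u|$ and $|v-u|$ are at most $n^{1/3}$ for large $n$. By Lemma 3(b), with probability $1-O(1/n)$ every such path has excess at least $-n^{0.2}$. This is a contradiction, and Theorem 1 follows. ∎
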